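\documentclass[10pt,a4paper]{article}
\usepackage{times,geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\overline{\mathbb B}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}

\title{Topological Regularity of $\Ric_2$ Limit Spaces in All Dimensions}
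\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Noncollapsed Ricci limit spaces are manifolds in dimension three, but not in higher dimensions. The second intermediate Ricci curvature $\Ric_2$ is the sum of two sectional curvatures with a common direction, and in dimension three it is the Ricci curvature. We prove that in every dimension $n\geq4$, a weakly noncollapsed limit of manifolds with $\Ric_2$ bounded below is homeomorphic to a smooth manifold, and that the convergence is realised by topological embeddings. This was known under a lower bound on the sectional curvature, by Perelman's stability theorem, and under a PIC1 lower bound, by Ricci flow. Each of those hypotheses implies ours. It follows that the finiteness theorem of Grove, Petersen and Wu needs only a lower bound on $\Ric_2$.

The proof uses neither triangle comparison nor Ricci flow. Its main step is the construction of strictly two-convex neighbourhoods of a definite size, which shows that every small metric ball lies in a smoothly embedded closed $n$-disc of comparable diameter. In particular, a complete manifold with $\Ric_2\geq0$ and Euclidean volume growth is diffeomorphic to $\R^n$.
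\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $(M_i,g_i,x_i)$ be complete, connected, pointed Riemannian $n$-manifolds with a uniform lower Ricci bound. Suppose that they are \emph{weakly noncollapsed}, meaning that $\Vol\B(x_i,1)\geq v>0$, and that they converge in the pointed Gromov-Hausdorff sense to $(X,d,x_0)$. Cheeger and Colding \cite{CC2} showed that $X$ is a manifold outside a closed set of codimension at least two; see \cite{CJN} for the finer structure of that set. When $n=3$ nothing needs to be removed. This was conjectured by Anderson, Cheeger, Colding and Tian, and was proved with Ricci flow by Simon \cite{Si} and Simon-Topping \cite{ST}; see also Hochard \cite{Ho}. McLeod and Topping \cite{MT1} then showed that the whole of $X$ is homeomorphic to one smooth manifold by a locally bi-H\"older map, and that large balls in $X$ embed in $M_i$ as Gromov-Hausdorff approximations.

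For $n=4$ these conclusions are false. Rescaled Eguchi-Hanson metrics converge to $\R^4/\{\pm1\}$, and Perelman \cite{Pe} found noncollapsed closed four-manifolds with positive Ricci curvature, bounded diameter and unbounded second Betti number. One therefore wants to know which curvature hypothesis is really responsible for the three-dimensional theorem.

Two hypotheses are known to force $X$ to be a manifold in all dimensions. The first is a lower bound on sectional curvature. Here the result follows from Perelman's stability theorem \cite{Ka1,Ka2}, and rests on Toponogov's theorem. The second is a PIC1 lower bound. Here the Ricci flow method survives, by work of Bamler, Cabezas-Rivas and Wilking \cite{BCW}, Lai \cite{La}, Hochard \cite{Ho} and McLeod-Topping \cite{MT2}. For $n\geq4$ neither hypothesis implies the other. In this paper we show that a simple common consequence of the two is enough.

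For $1\leq k\leq n-1$, we write $\Ric_k\geq-k\al$ if
\[
\sum_{a=1}^k\sec(e_0,e_a)\geq-k\al\qquad\text{for all orthonormal }e_0,e_1,\ldots,e_k.
\]
The condition weakens as $k$ increases, from $\sec\geq-\al$ at $k=1$ to $\Ric\geq-(n-1)\al$ at $k=n-1$. Thus $\Ric_2$ is the Ricci curvature when $n=3$. A PIC1 lower bound controls
$R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}$
for $\lambda\in[0,1]$, and a lower bound on $\Ric_2$ is the case $\lambda=0$ alone.

\begin{theorem}[{\bf\em $\Ric_2$ limit spaces are manifolds}]\label{main}
Let $n\geq4$ and $\al,v>0$. Suppose that $(M_i^n,g_i,x_i)$ are complete and connected, satisfy $\Ric_2\geq-2\al$ and $\Vol\B(x_i,1)\geq v$, and converge in the pointed Gromov-Hausdorff sense to $(X,d,x_0)$. Then $X$ is homeomorphic to a smooth $n$-manifold without boundary.

Moreover, there exist $R_i\to\infty$ and, for large $i$, open topological embeddings $\vph_i:\B(x_0,R_i)\to M_i$ such that
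\[
d_{g_i}(\vph_i(x_0),x_i)\to0\qquad\text{and}\qquad\sup_{x,y}\big|d_{g_i}(\vph_i(x),\vph_i(y))-d(x,y)\big|\to0 .
\]
For $r<R$ and large $i$ we have $\vph_i(\B(x_0,R))\supset\B(x_i,r)$. If $X$ is compact, then $M_i$ is homeomorphic to $X$ for all large $i$.
\end{theorem}

\noindent
By \cite{MT1} the statement is also true for $n=3$. The four-dimensional examples above show that $\Ric_2$ cannot be replaced by $\Ric_3$, although we do not determine the largest admissible $k$ for each $n\geq5$. Our homeomorphisms come with no H\"older estimate, so in that respect Ricci flow gives more where it applies. It can also give smooth stability; see Flower \cite{Fl} for Reifenberg PIC2 limit spaces.

\begin{corollary}[{\bf\em Finiteness and a sphere theorem}]\label{finite}
Fix $n\geq4$ and $\al,v,D>0$, and consider the closed connected $n$-manifolds with $\Ric_2\geq-2\al$, volume at least $v$ and diameter at most $D$.
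\begin{enumerate}
\item They fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\geq5$.
\item There is $\ep=\ep(n,\al,v)>0$ such that those with $\Ric\geq n-1$ and diameter at least $\pi-\ep$ are homeomorphic to $S^n$.
\end{enumerate}
\end{corollary}

\noindent
Under a lower sectional curvature bound, the first part is the theorem of Grove, Petersen and Wu \cite{GPW}. Under a lower bound on $\Ric_2$ we are not aware of an earlier proof, for any $n\geq 4$, even of the finiteness of homotopy types. With only a Ricci bound, both parts fail \cite{Pe,An2}.

The geometric content of Theorem \ref{main} lies in the following statement about smooth manifolds.

\begin{theorem}[{\bf\em Uniform Euclidean neighbourhoods}]\label{discs}
For $n\geq4$ and $v>0$ there is $\Lambda=\Lambda(n,v)$ with the following property. If $(M^n,g)$ is complete, $\Ric_2\geq-2$ and $\Vol\B(x,1)\geq v$, then for every $r\in(0,1]$ there is a smoothly embedded closed $n$-disc $D$ with
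\[
\B(x,r/\Lambda)\subset D\subset\B(x,r).
\]
Consequently, a complete connected $n$-manifold with $\Ric_2\geq0$ and Euclidean volume growth is diffeomorphic to $\R^n$.
\end{theorem}

\noindent
Uniform local contractibility was proved by Grove and Petersen \cite{GP} for sectional curvature, and by Zhu \cite{Zh} for Ricci curvature in dimension three. The last assertion of Theorem \ref{discs} was proved for weakly PIC1 manifolds by He and Lee \cite{HeL}.

Call a smooth function \emph{$k$-convex} at a point if its Hessian has nonnegative trace on every $k$-plane there, and \emph{strictly $k$-convex} if all these traces are positive. A critical point of a strictly $k$-convex function has index at most $k-1$. This link between partial curvature positivity and topology goes back to Sha \cite{Sha}, Wu \cite{Wu} and Shen \cite{Shen}, who obtain the convexity from a boundary or from infinity, assuming a sign on the curvature. With only a lower curvature bound, distance functions miss being $k$-convex by an error that Morse theory cannot absorb. We show that noncollapsing supplies the missing convexity, for every $k$.

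\begin{theorem}[{\bf\em Convex neighbourhoods}]\label{convex}
For $n\geq3$ and $v>0$ there is $\lambda=\lambda(n,v)\in(0,1)$ with the following property. Suppose that $(M^n,g)$ is complete, $\Ric_k\geq-k$ for some $1\leq k\leq n-1$, and $\Vol\B(x,1)\geq v$. Then for every $r\in(0,1]$ there is a compact connected smooth domain $\Om$ with
\[
\B(x,\lambda r)\subset\Om\subset\B(x,r)
\]
that is a regular sublevel set of a strictly $k$-convex Morse function defined near $\Om$. In particular, $\Om$ is built from handles of index at most $k-1$.
\end{theorem}

\noindent
For $k=1$, such functions were constructed by Perelman and Kapovitch by averaging distance functions, see \cite{Ka1}. Our proof, in Section \ref{secconvex}, is indirect. The obstruction is a hull, as in several complex variables and the work of Harvey and Lawson \cite{HL}. This hull obeys the same maximum principle as a $k$-dimensional minimal submanifold. Sets with that property, and their distance functions, were studied by White \cite{Wh}. As in the Heintze-Karcher inequality \cite{HK}, the tubes around such a set grow slowly, and this turns out to be incompatible with noncollapsing.

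Theorem \ref{discs} is deduced in Section \ref{secdiscs}. It makes $X$ a homology manifold, but a homology manifold need not be a manifold, and we do not have Perelman's theorem that $X$ is locally conical. In Section \ref{secstable} we prove stability over the manifold part of $X$, using controlled topology in the spirit of \cite{GPW}. In Section \ref{seccone} we consider non-manifold points of almost maximal density, and show that around all of them, at all small scales, the space resembles one fixed cone. Sections \ref{sechigh} and \ref{secfour} rule this out, by the disjoint discs property when $n\geq5$ and by a Reifenberg construction when $n=4$. Manifold recognition was applied to spaces with lower Ricci bounds earlier, in dimension three, by Bru\`e, Pigati and Semola \cite{BPS}. The proof is completed in Section \ref{secend}. The main results that we quote are stated in Appendices \ref{appA} and \ref{appB}.

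\section{Convex Neighbourhoods - Proof of Theorem \ref{convex}}\label{secconvex}

Let $A_0\subset K$ be compact subsets of a complete manifold $M$, where $A_0$ may be empty. Let $\cF$ be the set of smooth functions $f:M\to[0,\infty)$ that vanish on $A_0$ and are $k$-convex at each point of $K$. Define the \emph{hull}
\[
A:=\{a\in K:\text{ no }f\in\cF\text{ is both positive and strictly $k$-convex at }a\}.
\]
It is compact and contains $A_0$. Since $\cF$ is closed under addition, for each compact subset of $K\setminus A$ there is a single $f\in\cF$ that is positive and strictly $k$-convex throughout that subset.

\begin{lemma}[{\bf\em Local maximum principle}]\label{maxp}
If $a\in A\setminus A_0$, and $h$ is smooth near $a$ and strictly $k$-convex at $a$, then $h|_A$ does not have a local maximum at $a$.
\end{lemma}

\begin{proof}
Suppose it does. Subtract a small multiple of $d(a,\cdot)^2$ from $h$ and add a constant. We can then find $s>0$ such that $\cB(a,2s)$ misses $A_0$, the function $h$ is strictly $k$-convex on $\cB(a,2s)$, we have $h(a)>0$, and the compact set
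\[
E:=\{h\geq0\}\cap\big(\cB(a,2s)\setminus\B(a,s)\big)
\]
misses $A$. Let $\chi:\R\to[0,\infty)$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Let $\zeta\geq0$ be a cutoff supported in $\B(a,2s)$ and equal to $1$ on $\B(a,s)$. Then $\zeta\chi(h)$ is $k$-convex outside $E$, and it is positive and strictly $k$-convex at $a$. Choose $f\in\cF$ strictly $k$-convex on $E\cap K$. For large $C$ we have $\zeta\chi(h)+Cf\in\cF$, which contradicts $a\in A$.
\end{proof}

Suppose $A\neq\emptyset$, and write $\rho=d(\cdot,A)$ and $\rho_0=d(\cdot,A_0)$, with $\rho_0=\infty$ if $A_0=\emptyset$. Off $A$ the function $\rho$ is locally semiconcave. Hence it has a second order Taylor expansion almost everywhere, and its distributional Laplacian is at most its pointwise Laplacian. The point of the next lemma is that $n-2$ appears in place of the usual $n-1$.

\begin{lemma}[{\bf\em Improved Laplacian comparison}]\label{lap}
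If $\Ric_k\geq-k\al$ with $\al\geq0$, then almost everywhere on $\{0<\rho<\rho_0\}$ we have
\[
\Delta\rho\leq\frac{n-2}{\rho}+(n-1)\al\rho .
\]
\end{lemma}

\begin{proof}
Let $z$ be a point of this set at which $\rho$ has a second order expansion, with Hessian $S$. Put $L=\rho(z)$, and let $\gamma:[0,L]\to M$ be a unit speed minimising geodesic from a point $a\in A$ to $z$. Then $a\notin A_0$. Writing $\nu=\gamma'(L)=\nabla\rho(z)$, we have $S(\nu,\nu)=0$.

For small $w\in T_aM$, with parallel extension $W$, the curve $s\mapsto\exp_{\gamma(s)}W(s)$ has length
\[
L-\frac12\int_0^L\Rm(W,\gamma',\gamma',W)\,ds+O(|w|^3).
\]
If $\exp_aw\in A$, this length is at least $\rho(\exp_zW(L))$. Fix $\ep>0$ and set
\[
Q(w)=S(W(L),W(L))+\int_0^L\Rm(W,\gamma',\gamma',W)\,ds-\ep|w|^2,\qquad
h(\exp_aw)=\langle w,\gamma'(0)\rangle+\tfrac12Q(w).
\]
We have shown that $h\leq0$ on $A$ near $a$. For every $C$, the restriction of $h+Ch^2$ to $A$ therefore has a local maximum at $a$. The Hessian of $h+Ch^2$ at $a$ is $Q+2C\gamma'(0)\otimes\gamma'(0)$. If $Q$ had positive trace on every $k$-plane orthogonal to $\gamma'(0)$, then by compactness of the Grassmannian $h+Ch^2$ would be strictly $k$-convex at $a$ for large $C$. This is excluded by Lemma \ref{maxp}. Using the curvature bound and letting $\ep\downarrow0$, we obtain a $k$-plane $P\subset\nu^\perp$ with
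\begin{equation}\label{small}
\tr_PS\leq k\al L.
\end{equation}
If $k=n-1$ we are done.

If $k\leq n-2$, then \eqref{small} shows that the least eigenvalue of $S|_{\nu^\perp}$ is at most $\al L$. In this case we also have $\Ric_{n-2}\geq-(n-2)\al$. The second variation formula, applied with the fields $(s/L)W$, gives
\begin{equation}\label{upper}
\tr_{P'}S\leq(n-2)\big(L^{-1}+\al L\big)\qquad\text{for every $(n-2)$-plane }P'\subset\nu^\perp.
\end{equation}
This bounds the sum of the remaining eigenvalues, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $T\geq10$ be a large constant, to be chosen depending only on $n$ and $v$. Apply Theorem \ref{CC}(3), and rescale so that the scale $s$ found there becomes $1$. We may then assume that $\Ric_k\geq-k\al$ with $(n-1)\al(3T)^2\leq\frac12$, and that $\B(x,10T)$ is within pointed Gromov-Hausdorff distance $10^{-3}$ of a ball about the vertex of a metric cone. By Bishop-Gromov, balls of radius $T/10$ centred in $\B(x,3T)$ have volume at least $cT^n$, where $c=c(n,v)>0$. It suffices to find $\Om$ between $\B(x,1)$ and $\B(x,2)$. Take $K=\cB(x,3)$.

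\medskip\noindent\underline{Claim:} The hull of $A_0=\emptyset$ is empty, and the hull of $A_0=\cB(x,1)$ lies in $\B(x,2)$.

\medskip\noindent\underline{Proof:}
Suppose that one of these assertions fails. We first find a ball $B'$ of radius $T/10$ on which
\begin{equation}\label{farball}
T\leq\rho\leq3T\qquad\text{and}\qquad\rho_0-\rho\geq\tfrac12 .
\end{equation}
If $A_0=\emptyset$, any centre at distance $2T$ from $x$ will do. Otherwise there is $a\in A$ with $2\leq d(x,a)\leq3$. In an exact cone with vertex $x$, take the centre at distance $2T$ from $x$ on the ray through $a$. Each $w\in B'$ then makes an acute angle $\vartheta$ with that ray, with $\sin\vartheta\leq\frac1{20}$, and so
\[
d(w,a)\leq d(w,x)-(\cos\vartheta-\sin\vartheta)\,d(x,a)\leq d(w,x)-1.8 .
\]
Since $\rho_0(w)=d(w,x)-1$, this gives \eqref{farball} with enough room to pass from the cone to $M$.

Set $b=n-\frac32$. By Lemma \ref{lap}, we have $\Delta\rho\leq b/\rho$ in the distributional sense on $\{0<\rho<\min\{\rho_0,3T\}\}$. Let $\chi=\min\{1,2(\rho_0-\rho)\}$. Since $|\nabla\rho|=1$ and $\rho_0$ is $1$-Lipschitz (or $\chi\equiv1$), we have $\langle\nabla\chi,\nabla\rho\rangle\leq0$ almost everywhere off $A$. Let $\zeta$ be the piecewise linear function that vanishes outside $[1,3T]$ and equals $1$ on $[2,T]$. Testing the Laplacian inequality with $\chi\rho^{-b}\zeta(\rho)$ gives
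\[
\int_M\chi\,\rho^{-b}\,\zeta'(\rho)\geq0 .
\]
By \eqref{farball}, it follows that
\[
\frac{cT^n}{2T(3T)^b}\leq\Vol\{1\leq\rho\leq2\}\leq\Vol\B(x,5)\leq C(n).
\]
The left-hand side is a fixed multiple of $T^{1/2}$, so this is false for large $T$. \hfill$\dagger\dagger$

\medskip
By the claim, there is a function $f_0$ that is strictly $k$-convex on $K$. There is also a function $f_1\geq0$ that is $k$-convex on $K$, vanishes on $\cB(x,1)$ and is positive on $K\setminus\B(x,2)$. For large $C$, the function $f=f_0+Cf_1$ is strictly $k$-convex on $K$ and satisfies
\[
\max_{\cB(x,1)}f<\min_{K\setminus\B(x,2)}f .
\]
Both properties survive a small perturbation that makes $f$ a Morse function. Choose a regular value $t$ between these two numbers, and let $\Om$ be the component of $K\cap\{f\leq t\}$ containing $x$.
\end{proof}

\section{Uniform Euclidean Neighbourhoods - Proof of Theorem \ref{discs}}\label{secdiscs}

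\begin{proof}[Proof of Theorem \ref{discs}]
Take $\Om$ from Theorem \ref{convex} with $k=2$. It has the homotopy type of a graph, so $\pi_1(\Om)$ is torsion-free.

We first show, by Anderson's short loop argument \cite{An1}, that every loop in $\B(x,\mu r)$ contracts in $\Om$ if $\mu=\mu(n,v)\in(0,\lambda)$ is small. Such a loop, based at $x$, is homotopic to a product of loops of length at most $3\mu r$. Suppose that one of these represents a nontrivial element $\gamma\in\pi_1(\Om,x)$. Remove the cut locus from $\B(x,\lambda r/2)$, and lift what remains along minimising geodesics to a set $E$ in the universal cover of $\Om$. As $\gamma$ has infinite order, the sets $\gamma^qE$ for $0\leq q\leq\lambda/(6\mu)$ are disjoint. They lie in a ball of radius $\lambda r$ that does not meet the boundary. Volume comparison gives
\[
\frac{\lambda}{6\mu}\,c(n)\,v\,(\lambda r)^n\leq C(n)(\lambda r)^n,
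\]
which is false for small $\mu$.

Apply Theorem \ref{convex} again to obtain $\Om'$ with $\B(x,\lambda\mu r)\subset\Om'\subset\B(x,\mu r)$. After cancelling handles, $\Om'$ is a disc $D_0$ with $1$-handles attached. Let $D_1\subset\Int\Om$ be $D_0$ together with an outer collar. The map $\pi_1(\Om')\to\pi_1(\Om)$ is trivial, and removing $\Int D_0$ does not change $\pi_1(\Om)$. Hence the cores of the $1$-handles are homotopic in $\Int\Om\setminus\Int D_0$, relative to their ends, to disjoint embedded arcs in $\Int D_1$.

Since $n\geq4$, general position turns this homotopy into an isotopy, which extends to an ambient isotopy. A preliminary ambient isotopy makes the handles as thin as we wish. So a compactly supported diffeomorphism of $\Int\Om$ carries $\Om'$ into $D_1$. The preimage of $D_1$ is the required disc, with $\Lambda=(\lambda\mu)^{-1}$.

If $\Ric_2\geq0$ and the volume growth is Euclidean, then by scaling this conclusion holds for all $r>0$ with a single $\Lambda$. Thus $M$ is exhausted by smooth closed discs, each lying in the interior of the next. By the Palais-Cerf disc theorem, the region between two consecutive boundaries is diffeomorphic to $S^{n-1}\times[0,1]$. So $M$ is a disc with an open collar attached, and is diffeomorphic to $\R^n$.
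\end{proof}

\section{Stability over the Manifold Set}\label{secstable}

From now on $n\geq4$ is fixed, and a \emph{limit space} is a space $X$ as in the hypotheses of Theorem \ref{main}, for some $\al$ and $v$. This class is closed under rescaling and change of base point. By a diagonal argument, it is also closed under limits with uniform $\al$ and $v$. A \emph{manifold point} of $X$ is a point with a neighbourhood homeomorphic to $\R^n$.

We always realise Gromov-Hausdorff convergence inside one metric space. We say that maps between the spaces involved \emph{converge to the identity} if the distance by which they move points tends uniformly to zero.

By Theorem \ref{discs} and Bishop-Gromov, Theorem \ref{LC} applies to $M_i\to X$. Thus every limit space is an ANR homology $n$-manifold. Moreover, on any fixed ball there are continuous maps $p_i$ from $M_i$ to $X$, and $q_i$ from $X$ to $M_i$, that converge to the identity. The compositions $q_ip_i$ and $p_iq_i$ are homotopic to the inclusions through homotopies whose tracks have diameter tending to zero.

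We will use the following observation several times. Suppose that $U\subset X$ is open, that $\vph_i:U\to M_i$ are open embeddings converging to the identity, and that $K\subset U$ is compact. Then for some $s>0$ and all large $i$,
\begin{equation}\label{onto}
\vph_i(U)\text{ contains the $s$-neighbourhood of }\vph_i(K).
\end{equation}
Indeed, let $K'\subset U$ be a compact neighbourhood of $K$. Balls of a small fixed radius centred on $\vph_i(K)$ are connected and miss $\vph_i(\partial K')$, so they lie in $\vph_i(K')$.

\begin{proposition}[{\bf\em Stability over the manifold set}]\label{stable}
Let $M_i\to X$ be as in Theorem \ref{main}, and let $K\subset X$ be a compact set of manifold points. Then there are a neighbourhood $U$ of $K$ and, for large $i$, open embeddings $U\to M_i$ converging to the identity.
\end{proposition}

\begin{proof}
\emph{Step 1: $K=\{x\}$.} Choose $x_i'\to x$. By Theorem \ref{discs} there is $r>0$ such that each $\B(x_i',r)$ can be regarded as an open subset of a sphere $S_i\cong S^n$. Identify a neighbourhood of $x$ in $\B(x,r/2)$ with $\R^n$, so that $x=0$. Restrict $p_i$ to $\B(x_i',r)$, and for $0<t\leq3$ put
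\[
K_t=p_i^{-1}\{|\xi|\leq t\},\qquad U_t=S_i\setminus K_t .
\]
For large $i$ the sets $K_t$ are compact.

Fix $t<t'$ and let $i$ be large. Using $q_ip_i\simeq\id$, we see that $K_t$ is nonempty and contracts in $K_{t'}$. By Alexander duality, the inclusion $U_{t'}\to U_t$ is zero on reduced homology.

Every loop in $U_{t'}$ also contracts in $U_t$. To see this, span the loop by a disc in $S_i$, and fix $t<t_1<t_2<t'$. The preimage of $K_{t_1}$ in the disc can be enclosed in finitely many disjoint subdiscs whose boundaries map into $p_i^{-1}\{t_1<|\xi|<t_2\}$. Euclidean shells are simply connected, so for large $i$ these boundary curves contract in $p_i^{-1}\{t<|\xi|<t'\}$. Use these contractions to redefine the map on the subdiscs.

Applying both statements to finitely many intermediate radii, Theorem \ref{hur} shows that $U_{t'}$ contracts in $U_t$ for large $i$.

Let $\Sigma=\R^n/\{|\xi|\geq2\}\cong S^n$, and let $\bar p_i:S_i\to\Sigma$ be induced by $p_i$ on $K_2$ and constant elsewhere. Each neighbourhood $V'$ of a point of $\Sigma$ contains a neighbourhood $V$ such that, for large $i$, the set $\bar p_i^{-1}(V)$ is nonempty and contracts in $\bar p_i^{-1}(V')$. At the collapsed point we have just proved this, and at other points it follows from $q_ip_i\simeq\id$. We may therefore lift a fine triangulation of $\Sigma$ to $S_i$, one skeleton at a time, to obtain an approximate inverse of $\bar p_i$. The homotopy on $S_i\times[0,1]$ is built in the same way. Only finitely many pairs $(V,V')$ are needed for a given accuracy, so $\bar p_i$ is a $\de_i$-equivalence with $\de_i\to0$.

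By Theorem \ref{alpha} there are homeomorphisms $S_i\to\Sigma$ whose distance from $\bar p_i$ tends to zero. Their inverses, restricted to $\{|\xi|<1\}$, are the required embeddings.

\emph{Step 2: gluing.} It remains to show that if the proposition holds for $K_1$ and $K_2$, with embeddings $\vph_i^1$ and $\vph_i^2$, then it holds for $K_1\cup K_2$. Choose compact neighbourhoods $K_a'\subset\Int K_a''$ of $K_a$ inside the domain of $\vph_i^a$. By \eqref{onto}, the maps $(\vph_i^2)^{-1}\vph_i^1$ are defined on a fixed neighbourhood of $K_1''\cap K_2''$, and they converge to the identity. Theorem \ref{EK} gives homeomorphisms $H_i$ of the manifold part of $X$ that converge to the identity and agree with these maps on $K_1''\cap K_2''$.

Now use $\vph_i^1$ on $K_1'$ and $\vph_i^2H_i$ on $K_2'$. If a point of $K_1'$ and a point of $K_2'$ have the same image, then for large $i$ they are so close that both lie in $K_1''\cap K_2''$, and hence they are equal. The glued map is thus injective. It is open on the interior of its domain by invariance of domain.
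\end{proof}

\begin{corollary}\label{stable2}
Let $(X_l,z_l)\to(X,z)$ be limit spaces with uniform $\al$ and $v$. If the balls $\B(z_l,1)$ and $\B(z,1)$ are manifolds, then for large $l$ there are open embeddings $\B(z_l,\frac12)\to X$ converging to the identity.
\end{corollary}

\begin{proof}
By Proposition \ref{stable}, we can choose smooth manifolds $M_l$ so close to $X_l$ that $M_l\to X$ and there are open embeddings $\B(z_l,\frac12)\to M_l$ converging to the identity. The same proposition gives such embeddings $\B(z,\frac34)\to M_l$. By \eqref{onto} we may compose the former with the inverses of the latter.
\end{proof}

\begin{lemma}\label{isolated}
The set of non-manifold points of a limit space has no isolated point.
\end{lemma}

\begin{proof}
Suppose that $\B(x,2r_0)\setminus\{x\}$ is a manifold, with $r_0$ small, and let $x_i'\to x$. Let $\Lambda\geq1$ be such that the conclusion of Theorem \ref{discs} holds at $x_i'$ for $r\leq r_0$. Put $r_q=(10\Lambda)^{-q}r_0$.

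For $q\geq1$ and large $i$, take a disc between $\B(x_i',r_q/\Lambda)$ and $\B(x_i',r_q)$. Use Proposition \ref{stable} and \eqref{onto} to pull its boundary back to $X$. We obtain a compact set $E_q$, bounded by a bicollared sphere, with
\[
\B(x,r_q/2\Lambda)\subset E_q\subset\B(x,2r_q).
\]
The set $E_q\setminus\Int E_{q+1}$ is a compact manifold whose boundary consists of two spheres. It is connected because $X$ is. By Proposition \ref{stable}, a neighbourhood of it embeds in $\B(x_i',3r_q)$ for large $i$, and hence in $\R^n$. By the annulus theorem \cite{KS,Q1} it is homeomorphic to $S^{n-1}\times[0,1]$. Thus $E_1$ is the one-point compactification of $S^{n-1}\times[0,\infty)$, and $x$ is a manifold point.
\end{proof}

\section{Reduction to a Single Cone}\label{seccone}

Write $V(y,s)=\mathcal H^n(\B(y,s))/(\omega_ns^n)$ for the volume ratio, and $\theta(y)=\lim_{s\downarrow0}V(y,s)$ for the density. We write $r^{-1}X$ for $X$ with all distances divided by $r$. Under a Ricci bound, a space whose volume ratio is almost constant over a range of scales resembles a cone at each of those scales, but the cone may drift. Our hypothesis prevents the drift, because it implies a lower bound on $\Ric_{n-2}$.

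\begin{lemma}\label{nodrift}
Let $(X_l,y_l)$ be limit spaces with curvature parameters $\al_l\to0$. Suppose that $V(y_l,s)\to\theta>0$ uniformly for $s\in(0,R]$, for every $R$. Let $r_l\in(0,1]$. If $(X_l,y_l)$ and $(r_l^{-1}X_l,y_l)$ both converge, then their limits are isometric as pointed spaces.
\end{lemma}

\begin{proof}
By volume convergence we may replace $X_l$ by smooth manifolds, retaining the volume hypothesis for $s\geq r_l/l$. By scaling and Arzel\`a-Ascoli, it suffices to compare the closed unit balls of the two limits. We drop the index $l$, and write $V(s)=V(y,s)$, $\rho=d(y,\cdot)$ and $u=\rho^2/2$.

The function $u$ is locally semiconcave, so $\Hess u$ is a measure whose singular part is negative semidefinite. Off the cut locus, $\Hess u-g$ vanishes in the radial direction. Write its other eigenvalues as $\mu_a+\al\rho^2$, for $a=1,\ldots,n-1$. The comparison \eqref{upper} holds for any distance function, and shows that each $\sigma_a:=-\sum_{b\neq a}\mu_b$ is nonnegative. The $\mu_a$ are linear combinations of the $\sigma_a$, and $\sum\sigma_a=-(n-2)\sum\mu_a$. Therefore, as measures,
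\[
|\Hess u-g|\leq C\big(n-\Delta u+n\al\rho^2\big).
\]
Integration by parts gives
\[
\int(R^2-\rho^2)_+\,(n-\Delta u)=2(n+2)\,\omega_n\int_0^Rt^{n+1}\big(V(t)-V(R)\big)\,dt .
\]
Taking $R=4s$, we find that $e(s):=s^{-n}|\Hess u-g|(\B(y,3s))$ satisfies
\[
e(s)\leq C\int_0^1\tau^{n+1}\big(V(4\tau s)-V(4s)\big)\,d\tau+C'\al s^2 .
\]
Integrating over scales,
\begin{equation}\label{dini}
\int_r^1e(s)\,\frac{ds}s\leq C\int_0^1\tau^{n+1}\left(\int_{\tau r}^rV(4s)\,\frac{ds}s-\int_\tau^1V(4s)\,\frac{ds}s\right)d\tau+C'\al .
\end{equation}
The right-hand side tends to zero as $l\to\infty$, by dominated convergence.

For points $w,w'$ joined by a unique unit speed minimising geodesic $\sigma$, let $E(w,w')$ be the increment of $\langle\nabla u,\sigma'\rangle$ along $\sigma$, minus $d(w,w')$. If $u$ were smooth, $|E|$ would be at most the integral of $|\Hess u-g|$ along $\sigma$. Applying the segment inequality to mollifications of $u$ and using Fatou's lemma, we obtain
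\[
\iint_{\B(y,s)^2}|E|\leq Cs^{2n+1}e(s).
\]
For $z\in\B(y,1)$ off the cut locus, let $z_s$ be the point a fraction $s$ of the way from $y$ to $z$. The map $z\mapsto z_s$ is injective, and by Bishop's inequality its Jacobian is at least $(1-o(1))s^n$. Also $\partial_sz_s=\nabla u(z_s)/s$, so that $\partial_s\big(d(z_s,z_s')/s\big)=s^{-2}E(z_s,z_s')$ almost everywhere. Hence, by \eqref{dini},
\[
\iint_{\B(y,1)^2}\left|\frac{d(z_r,z_r')}r-d(z,z')\right|dz\,dz'\leq C\int_r^1e(s)\,\frac{ds}s\longrightarrow0 .
\]
Push the volume measure on $\B(y,1)$ forward by $z\mapsto(z,z_r)$, and pass to a subsequential limit measure on the product of the two limit balls. Its first marginal is $\mathcal H^n$. Its second marginal is at most $\mathcal H^n$ by the Jacobian bound, and so equals $\mathcal H^n$ because both balls have volume $\theta\omega_n$. By the last display, its support is the graph of an isometry between the closed balls. This isometry preserves the base points, since $\rho(z_r)=r\rho(z)$.
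\end{proof}

\begin{proposition}[{\bf\em Extremal non-manifold points}]\label{extremal}
Suppose that some $n$-dimensional limit space is not a manifold. Then there are limit spaces $X_l$ with non-manifold sets $N_l$, points $x_l\in N_l$, and a limit space $\cC=\R^j\times\Cone(Y)$ with vertex $o$, split as in Theorem \ref{CC}(2), with the following properties.
\begin{enumerate}
\item For all choices of $y_l\in N_l\cap\cB(x_l,1)$ and $r_l\in(0,1]$, the spaces $(r_l^{-1}X_l,y_l)$ have uniform $\al$ and $v$, and converge to $(\cC,o)$.
\item The cone $\cC$ is a manifold away from its axis, and $1\leq j\leq n-2$. The space $Y$ is a compact ANR homology manifold with the homology of $S^{n-j-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta_*$ be the supremum of the densities of non-manifold points, taken over all $n$-dimensional limit spaces. Then $0<\theta_*<1$ by Theorem \ref{CC}(4). Choose $x_l\in N_l$ with $\theta(x_l)\to\theta_*$. Rescale so that $\al_l\leq l^{-5}$ and $V(x_l,l^2)\geq\theta(x_l)-1/l$. Each $y\in N_l\cap\cB(x_l,1)$ then satisfies $V(y,l^2+1)\geq\theta_*-o(1)$ and $\theta(y)\leq\theta_*$. By Bishop-Gromov,
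\begin{equation}\label{pinch}
V(y,s)=\theta_*+o(1)\qquad\text{uniformly for }y\in N_l\cap\cB(x_l,1)\text{ and }s\in(0,l^2].
\end{equation}
After passing to a subsequence, $(X_l,x_l)$ converges to a cone $(\cC,o)$ with $\theta(o)=\theta_*$. Points off its axis have larger density, so they are manifold points.

By \eqref{pinch}, any subsequential limit of points $y_l\in N_l\cap\cB(x_l,1)$ has density $\theta_*$, and so lies on the axis. Translating along the axis, we see that $(X_l,y_l)\to(\cC,o)$. Part 1 now follows from Lemma \ref{nodrift}.

By Lemma \ref{isolated}, there are $z_l\in N_l$ with $r_l:=d(x_l,z_l)\in(0,1]$. In the limit of $(r_l^{-1}X_l,x_l)$, they subconverge to a point of density $\theta_*$ at distance $1$ from $o$. Thus $j\geq1$. Also $j<n$, because $\theta_*<1$.

The complement of the axis is homeomorphic to $\R^{j+1}\times Y$, so $Y$ is an ANR homology manifold of dimension $n-j-1$. Since $\cC$ is a homology manifold and $H_q(\cC,\cC\setminus\{o\})\cong\tilde H_{q-j-1}(Y)$, the space $Y$ has the homology of $S^{n-j-1}$. If $j=n-1$, then $Y$ would consist of two points and $\Cone(Y)$ would be a line, which is excluded.
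\end{proof}

In the next two sections we show that the situation of Proposition \ref{extremal} cannot occur, by proving that $x_l$ is a manifold point for large $l$.

\section{Manifold Recognition in Dimension at Least Five}\label{sechigh}

Assume $n\geq5$. If the images of two maps of the $2$-disc $D^2$ meet only at manifold points, then general position in finitely many charts makes them disjoint after an arbitrarily small change. To verify the disjoint discs property, it therefore suffices to remove intersections at non-manifold points.

The first lemma follows the pattern of Cannon's proof of the double suspension theorem; see \cite{Da}.

\begin{lemma}\label{conemfd}
The cone $\cC$ is a manifold.
\end{lemma}

\begin{proof}
Let $(u_a,w_a):D^2\to\R^j\times\Cone(Y)$ be continuous, for $a=1,2$. As $Y$ is path connected, any map of a finite graph into $\Cone(Y)$ can be pushed off the vertex by an arbitrarily small change. If the graph lies in $D^2$, this extends to a small change on $D^2$, since $\Cone(Y)$ is an ANR. By Baire's theorem, we may thus assume that $w_a$ avoids the vertex on the $1$-skeleta of a sequence of triangulations with mesh tending to zero. The preimage $Z_a$ of the vertex is then compact and zero-dimensional.

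We can therefore change $u_a$ slightly so that $u_a(Z_a)$ is finite. Since $j\geq1$, we can also arrange that $u_1(Z_1)$ and $u_2(Z_2)$ are disjoint. The two discs now do not meet on the axis, so Theorem \ref{EQ} applies.
\end{proof}

\begin{lemma}[{\bf\em Quantitative separation}]\label{sep}
For each $\eta\in(0,\frac1{10}]$ there is $\de\in(0,\eta]$ such that the following holds for large $l$. Let $y\in N_l\cap\cB(x_l,1)$, let $r\in(0,1]$, and let $f_1,f_2:D^2\to X_l$ be continuous. Then there are continuous maps $f_a'$ within $\eta r$ of $f_a$, and equal to $f_a$ outside $f_a^{-1}(\B(y,5r))$, such that every point of $f_1'(D^2)\cap\B(y,3r)$ is at distance at least $\de r$ from $f_2'(D^2)$.
\end{lemma}

\begin{proof}
Let $\sigma>0$ be small, and take a finite $\sigma$-net in $\B(o,6)\subset\cC$. Let $P$ be the $2$-complex whose simplices are the sets of at most three net points that have diameter at most $10\sigma$. By Theorem \ref{LC}, the inclusion of the vertices extends to a map $P\to\cC$ under which simplices have diameter at most $C\sigma$. By Lemma \ref{conemfd} and general position, this map is $\sigma$-close to two maps whose images are disjoint. Choose $\de\leq\eta$ so that these images are at least $2\de$ apart.

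Rescale so that $r=1$. By Proposition \ref{extremal}(1) and Theorem \ref{LC}(2), for large $l$, uniformly in $y$ and $r$, we can transfer these two maps to maps $\iota_1,\iota_2:P\to X_l$ whose images are at least $\de$ apart.

Given $f_a$, triangulate $D^2$ finely, and let $D_a$ be the union of the simplices whose images meet $\cB(y,4)$. Sending each vertex to a net point near its image defines a simplicial map $\pi_a:D_a\to P$, and $\iota_a\pi_a$ is $C\sigma$-close to $f_a$ on $D_a$. By Theorem \ref{LC}(2), it extends to a map $f_a'$ that is $C'\sigma$-close to $f_a$ and equal to $f_a$ outside $f_a^{-1}(\B(y,5))$. The constant $C'$ does not depend on $\sigma$, so we may assume that $C'\sigma\leq\eta$. Points outside $D_a$ are then mapped outside $\B(y,3.5)$, and the lemma follows.
\end{proof}

By volume comparison there is $Q=Q(n)$ such that, for $r\leq1$, any $r$-separated subset of $X_l$ can be coloured with $Q$ colours so that points of the same colour are more than $20r$ apart. Put $\eta_1=\frac1{10}$. Inductively, let $\de_q$ correspond to $\eta_q$ in Lemma \ref{sep}, and put $\eta_{q+1}=\de_q/10$. Fix $l$ so large that the lemma holds for each of $\eta_1,\ldots,\eta_Q$.

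Let $f_1,f_2:D^2\to\B(x_l,1)$ be continuous, and let $r>0$ be arbitrarily small. Colour a maximal $r$-separated subset of $N_l\cap\cB(x_l,1)$. For $q=1,\ldots,Q$ in turn, apply Lemma \ref{sep} with $\eta_q$ at all points of colour $q$. In total the maps move by at most $r/9$. After the $q$th step they move by at most $\de_qr/9$, which is too little to undo the separation achieved at that step. So the final maps have no intersection within distance $r$ of a coloured point, and hence none on $N_l$.

Thus $\B(x_l,1)$ has the disjoint discs property. It contains manifold points by Theorem \ref{CC}(4), so it is a manifold by Theorem \ref{EQ}. This contradicts $x_l\in N_l$.

\section{Manifold Recognition in Dimension Four}\label{secfour}

Assume $n=4$. Theorem \ref{EQ} is not available, so we construct a chart around $x_l$ directly, in the manner of Reifenberg; cf.\ \cite[Appendix 1]{CC2}.

Here $Y$ has dimension one or two. Homology manifolds of these dimensions are manifolds \cite{Bre}, so $Y$ is homeomorphic to $S^{3-j}$. By Ker\'ekj\'art\'o's theorem \cite{Ko}, we may choose the homeomorphism so that it conjugates the compact isometry group of $Y$ into $O(4-j)$. Extending it radially, and by the identity on $\R^j$, gives a homeomorphism
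\[
h:\cC\to\R^4
\]
that commutes with dilations and satisfies $|h(z)|=d(o,z)$. Every isometry of $\cC$ preserves the axis, and so is the product of an isometry of $\R^j$ and one induced by an isometry of $Y$. Hence $h$ conjugates isometries of $\cC$ to Euclidean isometries.

We write $X$, $N$ and $x$ for $X_l$, $N_l$ and $x_l$, and put $N'=N\cap\cB(x,1)$. The notation $o(1)$ refers to $l\to\infty$, uniformly over all points and scales. Let $m\geq200$ be an absolute constant, to be fixed in Lemma \ref{affine}, and let $r_k=m^{-k}$ for integers $k\geq0$.

For $y\in N'$, Proposition \ref{extremal}(1) gives an $o(1)r_k$-Gromov-Hausdorff approximation $\Phi_{y,k}:\B(y,R_lr_k)\to\B(o,R_lr_k)$ taking $y$ to $o$, where $R_l\to\infty$. Put $\phi_{y,k}=h\circ\Phi_{y,k}$. There is $\ep=o(1)$ such that the following hold.
\begin{enumerate}
\item[(a)] On $\B(y,50r_k)$ we have $\big||\phi_{y,k}|-d(y,\cdot)\big|\leq\ep r_k$, and the image of this ball is $\ep r_k$-dense in $\{|\xi|\leq50r_k\}$.
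\item[(b)] If $d(y,y')\leq10r_k$, then there are Euclidean isometries $I^k_{y'y}$ and $J^k_y$ such that, on $\B(y,50r_k)$,
\[
|\phi_{y',k}-I^k_{y'y}\phi_{y,k}|\leq\ep r_k\qquad\text{and}\qquad|\phi_{y,k+1}-J^k_y\phi_{y,k}|\leq\ep r_k .
\]
\end{enumerate}
For (b), note that after rescaling, the transition between two of the maps $\Phi$ subconverges to an isometry of $\cC$.

\begin{lemma}[{\bf\em Compatible affine normalisations}]\label{affine}
For a suitable $m$ and all large $l$, there are invertible affine maps $A_{y,k}$ of $\R^4$, for $y\in N'$ and $k\geq0$, such that whenever $d(y,y')\leq10r_k$, the maps
\[
A_{y,k}^{-1}A_{y',k}I^k_{y'y}\qquad\text{and}\qquad A_{y,k}^{-1}A_{y,k+1}J^k_y
\]
are $o(1)r_k$-close to the identity on $\{|\xi|\leq20r_k\}$.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $m$. We show by induction on $k$ that the first map is $\de r_k$-close to the identity, where $\de=m^2\ep$. For $k=0$ take $A_{y,0}=I^0_{xy}$.

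Suppose that level $k$ has been constructed. Rescale so that $r_k=1$, and omit the index $k$. Let $p$ range over a maximal $1$-separated subset of $N'$. Let $\beta\geq0$ be a smooth function on $\R^4$ that equals $1$ for $|\xi|\leq2$ and vanishes for $|\xi|\geq3$. For $y\in N'$ and $|\xi|\leq\frac12$ define
\[
G_y(\xi)=\frac{\sum_p\beta(I_{py}\xi)\,A_pI_{py}\xi}{\sum_p\beta(I_{py}\xi)},
\]
summing over the boundedly many $p$ with $d(p,y)\leq10$. The denominator is at least $1$, and only terms with $d(p,y)\leq4$ contribute. The inductive hypothesis gives
\begin{equation}\label{C2}
\|A_y^{-1}G_y-\id\|_{C^2}\leq C\de .
\end{equation}
Let $P_y$ be the first order Taylor polynomial of $G_y$ at $0$, and set $A_{y,k+1}=P_yJ_y^{-1}$. The assertion about the second map follows from \eqref{C2}.

Now let $d(y,y')\leq10/m$. By (a) and (b), the isometries $I_{py'}I_{y'y}$ and $I_{py}$ differ by at most $C\ep$ on the unit ball. Hence $A_y^{-1}G_{y'}I_{y'y}$ and $A_y^{-1}G_y$ differ by at most $C\ep$ in $C^2(\{|\xi|\leq\frac14\})$. Their Taylor polynomials $A_y^{-1}P_{y'}I_{y'y}$ and $A_y^{-1}P_y$ are taken at points at most $11/m$ apart. So \eqref{C2} gives
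\[
|P_y^{-1}P_{y'}I_{y'y}-\id|\leq C(\de m^{-2}+\ep)\qquad\text{on }\{|\xi|\leq30/m\}.
\]
On the same ball, $J_{y'}^{-1}I^{k+1}_{y'y}J_y$ differs from $I_{y'y}$ by at most $C\ep$, again by (a) and (b). So the error in the first map at level $k+1$ is at most $C(\de m^{-2}+\ep)=2C\ep$. This is at most $\de/m$ once $m\geq2C$, which closes the induction.
\end{proof}

Put $\psi_{y,k}=A_{y,k}\phi_{y,k}$. Define norms on $\R^4$ by $\|\xi\|_{y,k}=|L_{y,k}^{-1}\xi|/r_k$, where $L_{y,k}$ is the linear part of $A_{y,k}$. If $d(y,y')\leq5r_k$ and $k'\in\{k,k+1\}$, then Lemma \ref{affine} gives
\begin{equation}\label{compat}
\|\psi_{y',k'}-\psi_{y,k}\|_{y,k}=o(1)\ \text{ on }\B(y,10r_k),\qquad\text{and}\qquad
\|\cdot\|_{y',k'}=(1+o(1))\,m^{k'-k}\,\|\cdot\|_{y,k}.
\end{equation}
For $w\in\B(x,\frac12)$, let $r(w)=d(w,N)$, and let $y(w)\in N'$ be a nearest point of $N$. If $w\notin N$, let $k(w)$ be the $k$ for which $r_{k+1}<r(w)\leq r_k$. We abbreviate the subscript $(y(w),k(w))$ to $w$. Call a map $F$ from a subset of $\B(x,\frac14)\setminus N$ to $\R^4$ \emph{accurate} if
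\[
\|F(w)-\psi_w(w)\|_w=o(1)\qquad\text{throughout its domain.}
\]
By \eqref{compat}, on $\B(z,r(z)/2)$ this is equivalent to $\|F-\psi_z\|_z=o(1)$. Since $h^{-1}$ is uniformly continuous on bounded sets, an accurate map can identify two points of that ball only if their distance is $o(1)r(z)$.

\begin{lemma}\label{whitney}
For large $l$ there is a continuous accurate map $F:\B(x,\frac18)\setminus N\to\R^4$ such that
\begin{equation}\label{locinj}
F(w)\neq F(w')\qquad\text{whenever }0<d(w,w')<r(w)/2 .
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\B(x,\frac18)\setminus N$, put $s_z=r(z)/100$. The ball $\B(z,r(z))$ is a manifold, and so is $\cC$. Corollary \ref{stable2}, applied along arbitrary sequences of such points $z$, gives an open embedding of $\B(z,20s_z)$ into $\cC$ that is $o(1)r(z)$-close to $\Phi_z$. Composing with $A_zh$, we obtain an accurate open embedding $e_z:\B(z,20s_z)\to\R^4$. We will glue these embeddings together.

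Choose centres $z$ such that the balls $\B(z,s_z)$ cover $\B(x,\frac18)\setminus N$ and the balls $\B(z,s_z/5)$ are disjoint. Colour the centres with $Q$ colours, where $Q$ is an absolute constant, so that the balls $\B(z,20s_z)$ of each colour are disjoint. Put $t_q=2-q/Q$, and let $U_q$ be the union of the balls $\B(z,t_qs_z)$ of colour at most $q$. By induction we construct continuous accurate maps $F_q:U_q\to\R^4$ satisfying \eqref{locinj}, starting from $U_0=\emptyset$. The map $F_Q$ then proves the lemma.

Given $F_q$, let $U'$ be the union of the balls $\B(z,t_{q+1}s_z)$ of colour at most $q$. Let $z$ have colour $q+1$. Write $\tilde e=r_{k(z)}^{-1}A_z^{-1}e_z$ and $\tilde F=r_{k(z)}^{-1}A_z^{-1}F_q$, and put
\[
K=\tilde e\big(\overline{U'}\cap\cB(z,3s_z)\big)\subset\{|\xi|\leq2\}.
\]
The $(s_z/2Q)$-neighbourhood of $\overline{U'}\cap\cB(z,3s_z)$ lies in $U_q\cap\B(z,4s_z)$. Moreover $\tilde e$ is an open embedding that is $o(1)$-close to $r_{k(z)}^{-1}h\circ\Phi_z$. By the uniform continuity of $h^{-1}$ and the argument for \eqref{onto}, the set $\tilde e(U_q\cap\B(z,4s_z))$ therefore contains the $a$-neighbourhood of $K$, for some $a>0$ independent of $l$ and $z$.

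On that neighbourhood, $\tilde F\tilde e^{-1}$ is an embedding that is $o(1)$-close to the identity. Theorem \ref{EK} gives a homeomorphism $H$ of $\R^4$ that agrees with it on $K$ and is $o(1)$-close to the identity. Replacing $\tilde e$ by $H\tilde e$, we obtain an accurate embedding $e_z'$ that agrees with $F_q$ on $U'\cap\B(z,3s_z)$.

Define $F_{q+1}$ to be $F_q$ on $U'$, and $e_z'$ on each ball $\B(z,t_{q+1}s_z)$ of colour $q+1$. This map is continuous and accurate. By accuracy, we need only check \eqref{locinj} when $d(w,w')=o(1)r(w)$. In that case either both points lie in $U'$, where $F_{q+1}=F_q$, or both lie in a ball $\B(z,3s_z)$ of colour $q+1$, where $F_{q+1}=e_z'$.
\end{proof}

Extend $F$ to $\B(x,\frac18)$ by setting $F(y)=\lim_{k\to\infty}\psi_{y,k}(y)$ for $y\in N$. The limit exists by \eqref{compat}. We claim that for $y\in N'$ and $w\in\B(x,\frac18)$,
\begin{equation}\label{allscales}
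\|F(w)-\psi_{y,k}(w)\|_{y,k}=o(1)\qquad\text{whenever }d(y,w)\leq r_k .
\end{equation}
Indeed, in this situation $d(y,y(w))\leq2r_k$ and $k\leq k(w)$, where we set $k(w)=\infty$ on $N$. By \eqref{compat} we may replace $y$ by $y(w)$. We then pass from level $k$ to level $k(w)$ one step at a time. By \eqref{compat}, the errors sum to at most $o(1)\sum_{i\geq0}(2/m)^i$ in the norm of level $k$. This proves \eqref{allscales}.

For $y\in N'$, it follows that the oscillation of $F$ on $\B(y,r_k)$ is at most $C(2/m)^k$. Thus $F$ is continuous on $\B(x,\frac18)$.

It is also injective. Let $s=d(w,w')>0$. By \eqref{locinj} we may assume that $s\geq r(w)/2$. Choose $k$ with $r_{k+1}<3s\leq r_k$. Both points lie within $r_k$ of $y=y(w)$, and they are at least $r_k/3m$ apart. So their images under $\phi_{y,k}$ are at least $cr_k$ apart, where $c>0$ depends only on $h$ and $m$. For large $l$, \eqref{allscales} then gives $F(w)\neq F(w')$.

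By invariance of domain for homology manifolds \cite{Bre}, $F$ is a homeomorphism onto an open subset of $\R^4$. This contradicts $x\in N$.

\section{Global Regularity - Proof of Theorem \ref{main}}\label{secend}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{extremal} and Sections \ref{sechigh} and \ref{secfour}, every limit space is a topological manifold. We may therefore apply Proposition \ref{stable} to $K=\cB(x_0,R)$ for every $R$. Letting $R_i\to\infty$ sufficiently slowly gives the maps $\vph_i$, and \eqref{onto} gives the assertion about their images. If $X$ is compact, then for large $i$ the set $\vph_i(X)$ is open and closed in $M_i$, so $\vph_i$ is a homeomorphism.

It remains to find a smooth structure when $X$ is noncompact. Every noncompact connected four-manifold has one \cite{Q1}. For $n\geq5$, it suffices by \cite{KS} to lift the classifying map $X\to B\mathrm{Top}$ of the stable tangent microbundle to $BO$. Replace $X$ by a homotopy equivalent countable complex, and exhaust this by finite subcomplexes. A lift exists over each subcomplex, because every ball in $X$ is homeomorphic to an open subset of some $M_i$. The homotopy groups of $\mathrm{Top}/O$ are finite, so over each subcomplex there are only finitely many homotopy classes of lifts. The inverse limit of these nonempty finite sets is nonempty, and homotopy extension produces a global lift.
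\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
The class is Gromov-Hausdorff precompact, and Theorem \ref{main} applies to each convergent sequence in it. So it contains no infinite sequence of pairwise non-homeomorphic manifolds. A closed topological manifold of dimension at least five has only finitely many smooth structures up to diffeomorphism \cite{KS}. This proves the first part.

If the second part failed, a sequence of counterexamples with diameters tending to $\pi$ would subconverge to a spherical suspension $X$, by \cite{CC1}. By Theorem \ref{main}, $X$ is a closed manifold, and it is homeomorphic to the late terms of the subsequence. The complement of either pole is an open cone whose vertex is a manifold point. By dilating a chart at the vertex, we see that this cone is a monotone union of open cells. It is therefore an open cell, and a closed manifold covered by two open cells is a sphere \cite{Br}. This is a contradiction.
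\end{proof}

\appendix

\section{Appendix - Results from Cheeger-Colding Theory}\label{appA}

\begin{theorem}[\cite{Co,CC1,CC2}]\label{CC}
Let $X$ be a weakly noncollapsed limit of complete $n$-manifolds with $\Ric\geq-(n-1)\al_i$, where $\al_i$ is bounded.
\begin{enumerate}
\item The volumes of balls converge to the $\mathcal H^n$-measures of the limit balls, and the same holds for noncollapsed sequences of such spaces $X$. The Bishop-Gromov inequality holds on $X$, which has Hausdorff dimension $n$, and $0<\theta\leq1$.
\item If $\al_i\to0$ and $V(o,\cdot)$ is constant, then $X$ is a metric cone with vertex $o$. It then splits as $\R^j\times\Cone(Y)$, where $Y$ is compact and $\Cone(Y)$ contains no line. The points of the \emph{axis} $\R^j\times\{\text{vertex}\}$ have density $\theta(o)$, and all other points have larger density.
\item Given $n,v,L,\ep$, there is $\lambda>0$ with the following property. If $M^n$ is complete, $\Ric\geq-(n-1)$, $\Vol\B(x,1)\geq v$ and $r\leq1$, then for some $s\in[\lambda r,\ep r]$ the ball $\B(x,Ls)$ is within pointed Gromov-Hausdorff distance $\ep s$ of the ball of radius $Ls$ about the vertex of a metric cone.
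\item There is $\theta_n<1$ such that every point of $X$ with density greater than $\theta_n$ is a manifold point. Such points are dense.
\end{enumerate}
\end{theorem}

\noindent
In part 2, a point of density $\theta(o)$ has constant volume ratio, so it is a second vertex and lies on a line through $o$. Part 3 follows from the almost volume cone theorem, after using Bishop-Gromov and the pigeonhole principle to find a long range of scales over which the volume ratio is almost constant.

We also use the segment inequality of \cite{CC1}. If $\Ric\geq-(n-1)$, $s\leq1$ and $f\geq0$, and $\sigma_{ww'}$ denotes a minimising geodesic from $w$ to $w'$, then
\[
\iint_{\B(y,s)^2}\Big(\int_{\sigma_{ww'}}f\Big)\,dw\,dw'\leq C(n)\,s\,\Vol\B(y,s)\int_{\B(y,2s)}f .
\]

\section{Appendix - Results from Geometric Topology}\label{appB}

An \emph{ANR homology $n$-manifold} is a locally compact, separable, finite-dimensional metric absolute neighbourhood retract whose local integral homology groups are those of $\R^n$.

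\begin{theorem}[Uniform local connectivity \cite{Pt,GPW}]\label{LC}
Let $(Z_i,z_i)\to(Z,z)$ be proper length spaces, all of dimension at most $n$. Suppose that for each $R$ there are $\Lambda$ and $r_0>0$, independent of $i$, such that for $y\in\B(z_i,R)$, $r\leq r_0$ and $q\leq n+1$, every map $S^q\to\B(y,r)$ contracts in $\B(y,\Lambda r)$.
\begin{enumerate}
\item The space $Z$ has the same property, with controlled constants, and is an ANR.
\item Let $f$ be a possibly discontinuous map from a compact metric space of dimension at most $n+1$ into the $R$-ball of one of these spaces. Suppose that each point has a neighbourhood on which $f$ has oscillation less than $\ep$, and that the restriction of $f$ to a closed set $E$ is continuous. If $C\ep\leq1$, then $f$ is within $C\ep$ of a continuous map that agrees with $f$ on $E$. Here $C$ depends only on $n$ and the constants above.
\item If the $Z_i$ are $n$-manifolds, then $Z$ is a homology $n$-manifold.
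\end{enumerate}
\end{theorem}

\noindent
These results are usually stated for compact spaces. Their proofs, by extension over successive skeleta and by duality in small balls, are local.

\begin{theorem}[Eventual Hurewicz theorem \cite{Fe}]\label{hur}
For each $n$ there is $m$ with the following property. Let $U_0\subset\cdots\subset U_m$ be nonempty open subsets of $S^n$. Suppose that each inclusion $U_q\to U_{q+1}$ is zero on reduced integral homology, and that every loop in $U_q$ contracts in $U_{q+1}$. Then $U_0$ contracts in $U_m$.
\end{theorem}

\noindent
A map $p:S\to\Sigma$ is a \emph{$\de$-equivalence} if it has a homotopy inverse for which the tracks of both homotopies, measured in $\Sigma$, have diameter less than $\de$.

\begin{theorem}[$\al$-approximation; \cite{CF} for $n\geq5$, \cite{FW} for $n=4$]\label{alpha}
Let $\Sigma$ be a closed topological $n$-manifold with a fixed metric, where $n\geq4$. For every $\ep>0$ there is $\de>0$ such that each $\de$-equivalence from a closed $n$-manifold to $\Sigma$ is $\ep$-close to a homeomorphism.
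\end{theorem}

\begin{theorem}[Deformation of embeddings \cite{EK}]\label{EK}
Let $U$ be an open neighbourhood of a compact set $K$ in a topological manifold $Z$ with a fixed metric. For every $\ep>0$ there is $\de>0$ such that each embedding $U\to Z$ within $\de$ of the inclusion agrees on $K$ with a homeomorphism of $Z$ that is within $\ep$ of the identity.
\end{theorem}

\noindent
If $Z=\R^n$, $K\subset\{|\xi|\leq2\}$ and $U$ is the $a$-neighbourhood of $K$, then $\de$ can be chosen to depend only on $n$, $a$ and $\ep$. To see this, enlarge $K$ to a union of cubes from a grid much finer than $a$, which leaves only finitely many cases.

A metric space has the \emph{disjoint discs property} if any two maps of $D^2$ into it can be uniformly approximated by maps with disjoint images.

\begin{theorem}[Edwards and Quinn; see \cite{Da,Q2}]\label{EQ}
Let $n\geq5$. A connected ANR homology $n$-manifold that has the disjoint discs property, and has at least one manifold point, is a topological manifold.
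\end{theorem}

\end{document}
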